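\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Ric}{\operatorname{Ric}}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}
\numberwithin{table}{section}

\begin{document}
\title[Cusps and Poincar\'e--Einstein metrics]{Cusps, Dehn surgery, and Poincar\'e--Einstein metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove three results about Poincar\'e--Einstein four-manifolds.
\begin{itemize}
\item[(i)] Every closed three-manifold is the boundary at infinity of such a manifold, for a nonempty open set of conformal classes.
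\item[(ii)] Any two closed connected oriented three-manifolds together bound a simply connected example, and every finitely presented group is the fundamental group of an example.
\item[(iii)] The rank two cusps of a hyperbolic four-manifold can be closed up by an Einstein metric in a way that performs Dehn filling on the boundary at infinity. The filling slopes may be short. This implies (i) and (ii).
\end{itemize}
\end{abstract}
\maketitle

\section{Introduction}\label{intro}

This paper is about the topology at infinity of complete four-dimensional Einstein manifolds whose ends are asymptotically hyperbolic.

Let $X$ be the interior of a compact connected four-manifold $\overline X$ with nonempty boundary $M$, and let $\rho$ be a defining function for $M$. A metric $g$ on $X$ is \textit{conformally compact} if $\rho^2g$ extends to a $C^2$ metric on $\overline X$. The induced conformal class on $M$ is the \textit{conformal infinity} of $g$. We call $g$ \textit{Poincar\'e--Einstein} if this class is smooth and
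\begin{align}
\Ric(g)=-3g.
\end{align}
In dimension four the compactification can then be taken to be smooth \cite{CDLS}.

Let $\Delta_L$ be the Lichnerowicz Laplacian on symmetric $2$-tensors. A Poincar\'e--Einstein metric is \textit{nondegenerate} if $L=\Delta_L+6$ has trivial $L^2$ kernel. In that case every nearby conformal class on $M$ is also the conformal infinity of a Poincar\'e--Einstein metric on $X$, see \cite{Biq} and \cite[Theorem A]{Lee}.

Our results are stated in the next three subsections. The first two are consequences of the third.

\subsection{Boundaries at infinity}

The basic existence problem in the subject asks which conformal manifolds are conformal infinities. Its topological form is the following question.
\begin{center}
\textit{Which closed three-manifolds bound a Poincar\'e--Einstein manifold?}
\end{center}
Cobordism gives no obstruction, but the known constructions reach only special manifolds. There are examples for the sphere \cite{Ped,GL,Hit}, for circle bundles over surfaces \cite{PP}, and for lens spaces \cite{CS}. Convex cocompact hyperbolic manifolds give examples with conformally flat infinity. From given examples one can form boundary connected sums \cite{MP} and resolve certain orbifold points \cite{Biq2}. One can also fill cusps of rank three \cite{Cra,LL}. The last two operations do not change the topology of the boundary.

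To the best of our knowledge, the question was open even for hyperbolic $M$. The hyperbolic metric on $M\times\RR$ has two copies of $M$ at infinity, and the $\eta$-invariant obstructs replacing one half of it by a compact oriented hyperbolic manifold \cite{LR}. Our first result answers the question completely.

\begin{theorem}\label{main}
Let $M$ be a nonempty closed three-manifold, not necessarily connected or orientable, and let $\varepsilon>0$. Then $M$ is the boundary of a compact connected four-manifold whose interior $X$ carries a nondegenerate Poincar\'e--Einstein metric with
\begin{align}\label{sec}
-\tfrac32-\varepsilon\le \sec\le\varepsilon .
\end{align}
Moreover, $X$ can be chosen orientable if $M$ is orientable, and with $\pi_1(X)=\ZZ/2\ZZ$ if $M$ is connected.
\end{theorem}

The proof is in Section \ref{pfmain}. By nondegeneracy, an open set of conformal classes on $M$ is filled. We do not prescribe the conformal class.

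\begin{remark}
The upper bound in \eqref{sec} cannot be lowered to $0$. Suppose that $M$ is connected with finite fundamental group and that $\sec\le0$. Then $\pi_1(X)$ is torsion free, so a collar of $M$ lifts to an end of the universal cover $\RR^4$. This forces $M$ to be simply connected.
\end{remark}

\subsection{Wormholes and fundamental groups}

Poincar\'e--Einstein manifolds with disconnected boundary are known as \textit{wormholes}. By theorems of Witten--Yau and Cai--Galloway, each boundary component of a wormhole has negative Yamabe constant \cite{WY,CG}. The standard examples are the hyperbolic metrics on $M\times\RR$, see \cite{MM}. The next result shows that a large fundamental group is not needed, either in the interior or at infinity.

\begin{theorem}\label{worm}
The following hold.
\begin{itemize}
\item[(a)] For any closed connected oriented three-manifolds $M_1$ and $M_2$, there is a simply connected nondegenerate Poincar\'e--Einstein manifold with oriented boundary $M_1\sqcup M_2$.
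\item[(b)] Every finitely presented group is the fundamental group of an orientable nondegenerate Poincar\'e--Einstein four-manifold.
\end{itemize}
\end{theorem}

This is proved in Section \ref{pfworm}. In particular, there are simply connected wormholes joining two three-spheres.

\begin{remark}
For connected $M$, the double cover of the manifold in Theorem \ref{main} is a wormhole, so its conformal infinity has negative Yamabe constant. We do not know whether every connected orientable $M$ bounds a simply connected Poincar\'e--Einstein manifold.
\end{remark}

\subsection{Filling cusps of rank two}

On the upper half space $\HH^4$ we use coordinates $(z,u,\xi)\in\RR_+\times\RR\times\RR^2$, and we put $r=\sqrt{z^2+u^2}$. The \textit{rank two cusp} of a lattice $\Lambda\subset\RR^2$ is
\begin{align}\label{cusp}
C_\Lambda=\{r\ge1\}/\Lambda,\qquad g=z^{-2}\big(dz^2+du^2+|d\xi|^2\big).
\end{align}
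Adding the points with $z=0$ gives $\overline C_\Lambda$.

Let $(W,g)$ be a complete connected hyperbolic four-manifold. We call $W$ \textit{admissible} if it is the interior of a manifold $\overline W$, with a boundary defining function $\rho$, such that:
\begin{itemize}
\item $\rho^2g$ extends to a smooth metric on $\overline W$;
\item $\overline W$ is the union of a compact set and finitely many disjoint cusps $\overline C_{\Lambda_j}$, on each of which $\rho=z/r$.
\end{itemize}
Each cusp contains two ends of $\partial\overline W$, given by $u\to\pm\infty$. Both have cross-section $\RR^2/\Lambda_j$.

A set of \textit{filling data} consists of vectors $c_j,b_j^+,b_j^-\in\Lambda_j$ such that $\{c_j,b_j^+\}$ and $\{c_j,b_j^-\}$ are bases of $\Lambda_j$. We write $M(b)$ for the closed three-manifold obtained from $\partial\overline W$ by Dehn filling the end $u\to\pm\infty$ of the $j$th cusp along $b_j^\pm$.

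\begin{theorem}\label{fill}
Let $W$ be admissible and let $\varepsilon>0$. There is a number $\ell$ with the following property. For all filling data with $\min_j|c_j|\ge\ell$, there is a nondegenerate Poincar\'e--Einstein manifold $X$ with boundary $M(b)$ which satisfies \eqref{sec}. It is orientable if $W$ is, and $\pi_1(X)$ is the quotient of $\pi_1(W)$ by the normal closure of the $\Lambda_j$.
\end{theorem}

This is proved in Section \ref{filling}. The long slopes $c_j$ bound discs only in the interior of $X$. The slopes $b_j^\pm$, which determine the boundary, need not be long.

The construction resembles one of Lock and Viaclovsky \cite[Section 5]{LV}, who used theirs to realize new spherical space forms as the ends of anti-self-dual ALE spaces. They divide an explicit model by a group containing an element that acts antipodally on a two-sphere. They then remove the remaining singularity by gluing in an unobstructed toric space, and obtain manifolds with fundamental group $\ZZ/2\ZZ$. In our setting the antipodal quotient is a hyperbolic line bundle over a link complement in $S^1\times\RP^2$. What remains to be removed are its cusps, and the toric spaces are disc bundles over $S^2$.

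The use of the anti-de Sitter soliton to close a cusp is due to Anderson \cite{And}, see also \cite{Bam,Cra}. Those papers treat cusps of maximal rank. Letting the soliton vary slowly over a base is an idea familiar from the physics literature \cite{BHMR}.

\section{Background}

\subsection{Admissible hyperbolic manifolds}\label{hyp}

Let $Y_0$ be a connected complete hyperbolic three-manifold of finite volume whose cusps have torus cross-sections. Let $Y\to Y_0$ be a double cover, possibly disconnected, which is trivial over each cusp. Let $\sigma$ be its deck transformation, and define
\begin{align}\label{line}
W=(Y\times\RR)/\big((y,t)\sim(\sigma y,-t)\big),\qquad g=dt^2+\cosh^2t\,g_Y .
\end{align}
This is a complete hyperbolic metric on a real line bundle over $Y_0$.

Write a cusp of $Y_0$ as $\{r\ge1\}\times\RR^2/\Lambda$ with metric $r^{-2}(dr^2+|d\xi|^2)$. The substitution $z=r/\cosh t$, $u=r\tanh t$ identifies the part of $W$ above it with $C_\Lambda$. Hence $W$ is admissible, with $\rho=1/\cosh t$ and $\partial\overline W=Y$. The two ends in $\overline C_\Lambda$ are the two lifts of the cusp to $Y$.

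We will also use Klein combination. Near a boundary point outside the cusps, an admissible manifold contains small embedded half spaces. Remove one half space from each of two admissible manifolds, and identify the bounding hyperplanes by an isometry. The result is again admissible, has the same cusps, and is the boundary connected sum of the two.

\subsection{The soliton}

The anti-de Sitter soliton \cite{HM} is the metric
\begin{align}\label{soliton}
g_S=s^{-2}\bar g_S,\qquad \bar g_S=\frac{ds^2}{1-s^3}+(1-s^3)\,d\theta^2+dx^2+dv^2,
\end{align}
where $0<s\le1$, $\theta\in\RR/\frac{4\pi}{3}\ZZ$ and $(x,v)\in\RR^2$. With this period, the first two terms of $\bar g_S$ form a smooth metric on a closed disc $D$ with center $s=1$ and boundary $s=0$. Thus $g_S$ is a complete metric on $S=\operatorname{int}(D)\times\RR^2$.

Number the coordinate directions $s,\theta,x,v$ from $1$ to $4$. The curvature operator is diagonal in the coordinate planes, with sectional curvatures
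\begin{align}\label{curv}
K_{12}=K_{34}=-1+s^3,\qquad K_{13}=K_{14}=K_{23}=K_{24}=-1-\tfrac12s^3 .
\end{align}
It follows that $\Ric(g_S)=-3g_S$ and $-\frac32\le\sec\le0$.

\subsection{The linearized operator}\label{lin}

We write $\Delta=\operatorname{tr}\nabla^2$ on functions and $(\mathring Rh)_{ij}=R_{ikjl}h^{kl}$, so that $\mathring Rg=\Ric$. When $\Ric=-3g$,
\begin{align}
L=\nabla^*\nabla-2\mathring R .
\end{align}

Let $C^k_\nu=\rho^\nu C^{k,1/2}$ be the weighted H\"older space of symmetric $2$-tensors, with all norms taken with respect to $g$. Suppose that $\rho^2g$ is a $C^{2,1/2}$ metric on $\overline X$ and that $|d\rho|_{\rho^2g}=1$ on the boundary. We use the following result of Lee \cite[Theorem C and Proposition D]{Lee}. The operator $L$ has no indicial roots with real part in $(0,3)$. For $0<\nu<3$, the map $L:C^2_\nu\to C^0_\nu$ is Fredholm of index zero, and its kernel is the $L^2$ kernel.

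Throughout the paper we fix the weight $\nu=7/4$.

\subsection{Three-manifolds}\label{three}

All of our knots have solid torus neighborhoods. A surgery is \textit{integral} if its slope meets the meridian once. By a continued fraction expansion, any Dehn surgery on a knot can be replaced by integral surgery on a link in a neighborhood of that knot.

Every closed connected oriented three-manifold is obtained by integral surgery from $S^3$ \cite{Lic1,Wal}, and therefore also from $S^1\times S^2$. Every closed connected nonorientable three-manifold is obtained by surgery from the nonorientable $S^2$-bundle over $S^1$ \cite{Lic2}.

We also need a theorem of Myers \cite{Mye}, combined with Thurston's hyperbolization theorem \cite{Thu}. Let $E$ be a compact connected three-manifold, possibly nonorientable, whose boundary is a union of tori. Then every knot in $E$ is homotopic to a knot $J$ such that $\operatorname{int}(E)\setminus J$ has a complete hyperbolic metric of finite volume.

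\section{Vanishing theorems}

Here we show that the three spaces which arise as limits in the gluing construction are unobstructed. The tensors that occur need not be square integrable, so we require explicit lower bounds for $L$. The first of these is Koiso's argument \cite{Koi}.

\begin{lemma}\label{gap}
Let $k$ be a compactly supported symmetric $2$-tensor. Then
\begin{align}\label{V}
\int\langle Lk,k\rangle\ge\int V|k|^2,
\end{align}
where $V=2$ on a hyperbolic four-manifold and $V=(6-3s^3)/5$ on $S$.
\end{lemma}

\begin{proof}
The operator $L$ preserves the splitting into pure trace and trace-free tensors, and it equals $\nabla^*\nabla+6$ on the first summand. So assume that $k$ is trace-free. Put $m=s^3$ on $S$, and $m=0$ in the hyperbolic case.

By \eqref{curv}, $\mathring R$ multiplies the off-diagonal entry $k_{ij}$ by $-K_{ij}$. The diagonal tensors $(1,-1,0,0)$, $(0,0,1,-1)$ and $(1,1,-1,-1)$ are eigenvectors with eigenvalues $1-m$, $1-m$ and $1+2m$. Hence
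\begin{align}\label{Rbound}
\langle\mathring Rk,k\rangle\le(1+2m)|k|^2 .
\end{align}
Let $T_{ijl}=\nabla_ik_{jl}-\nabla_jk_{il}$. Integration by parts gives
\begin{align*}
\int|\nabla k|^2=\int\Big(\tfrac12|T|^2+|\operatorname{div}k|^2+3|k|^2+\langle\mathring Rk,k\rangle\Big),
\end{align*}
and therefore
\begin{align}\label{first}
\int\langle Lk,k\rangle\ge\int(2-2m)|k|^2 .
\end{align}
This settles the hyperbolic case.

On $S$, a function of $s$ alone has Laplacian $\Delta w=s^4\big(s^{-2}(1-s^3)w'\big)'$. So the positive function $w=s^3$ satisfies $\Delta w=-9mw$. It follows that $\int|d\psi|^2\ge\int9m\psi^2$ for every compactly supported Lipschitz function $\psi$. Taking $\psi=|k|$, and using Kato's inequality and \eqref{Rbound}, we get
\begin{align}\label{second}
\int\langle Lk,k\rangle\ge\int(5m-2)|k|^2 .
\end{align}
Now add $\frac45$ of \eqref{first} to $\frac15$ of \eqref{second}.
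\end{proof}

\begin{proposition}\label{liouville}
A solution of $Lh=0$ vanishes in each of the following cases.
\begin{itemize}
\item[(a)] $h$ is defined on an admissible manifold $W$, and $|h|\le C\rho^\nu$.
\item[(b)] $h$ is defined on $\HH^4$, is invariant under translations of $\xi$, and satisfies $|h|\le C(z/r)^\nu$.
\item[(c)] $h$ is defined on $S$, and $|h|\le C\big(s/\min(\hat r,1)\big)^\nu$, where $\hat r=\sqrt{s^2+v^2}$.
\end{itemize}
\end{proposition}

\begin{proof}
In case (b) we work on $\HH^4/\ZZ^2$. It suffices to find a positive locally Lipschitz function $\phi$ and a constant $\gamma>0$ such that
\begin{align}\label{agmon}
\phi h\in L^2,\qquad |d\log\phi|^2\le V-\gamma .
\end{align}
Indeed, let $\psi$ be Lipschitz with compact support. Since $Lh=0$, the quadratic form of $L$ takes the value $\int|d\psi|^2|h|^2$ on $\psi h$. Lemma \ref{gap} then gives $\int V\psi^2|h|^2\le\int|d\psi|^2|h|^2$. By completeness there are compactly supported cutoffs $\chi_i\nearrow1$ with $\sup|d\chi_i|\to0$. Taking $\psi=\chi_i\phi$ and passing to the limit yields $\gamma\int\phi^2|h|^2\le0$.

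In polar coordinates $z=r\sin\alpha$, $u=r\cos\alpha$, we have
\begin{align}\label{polar}
(z/r)^{2\nu}\,z^{-4}\,dz\,du=r^{-3}(\sin\alpha)^{-1/2}\,dr\,d\alpha .
\end{align}
In case (a), take $\phi=1$. The function $\rho^{2\nu}$ is integrable on the cusps by \eqref{polar}, and on the rest of $W$ because $2\nu>3$.

In case (b), take $\phi=\min(r,1)^{21/20}$. Then $\phi h\in L^2$ by \eqref{polar}, and $|d\log\phi|\le21/20<\sqrt2$.

In case (c), take
\begin{align*}
\phi=\min(\hat r,\tfrac14)^{21/20}\exp\big(-\tfrac1{100}\sqrt{x^2+v^2}\,\big).
\end{align*}
The volume form is $s^{-4}\,ds\,d\theta\,dx\,dv$. So $\phi h$ is square integrable on $\{\hat r\le1\}$ by \eqref{polar}, and on $\{\hat r\ge1\}$ because $2\nu>3$. Both $\log\hat r$ and $\sqrt{x^2+v^2}$ have gradient of length at most $1$. Where $\hat r<\frac14$, we get $|d\log\phi|^2\le1.06^2<1.13$, while $V>1.19$. Where $\hat r>\frac14$, we get $|d\log\phi|^2\le10^{-4}$, while $V\ge\frac35$. Thus \eqref{agmon} holds.
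\end{proof}

\section{Filling cusps}\label{filling}

Fix an admissible manifold $W$. In Section \ref{approx} we build an approximate Einstein metric from filling data and a small parameter $\eta>0$. In Section \ref{inverse} we invert the linearized operator, and in Section \ref{pffill} we solve the Einstein equation. All constants depend only on $W$. In particular, they are independent of $\eta$ and of the filling data.

\subsection{Approximate solutions}\label{approx}

We treat one cusp at a time and drop the index $j$. Put $\lambda=3|c|/4\pi$, and assume that $\lambda\ge1/\eta$. Choose orthonormal coordinates $(\xi_1,\xi_2)$ in which $c=(|c|,0)$, and rescale by
\begin{align}\label{rescale}
(z,u,\xi_1,\xi_2)=\lambda\,(s,v,\theta,x).
\end{align}
In the $(\theta,x)$-plane, $c$ becomes $(4\pi/3,0)$. After a change of sign, $b^\pm$ becomes $(\tau_\pm,a)$ with $a>0$. Thus $\RR\times\RR^2/\Lambda$ is a principal circle bundle with fiber $c$ over a flat cylinder. The base has metric $k=dv^2+dx^2$, and $\vartheta=d\theta$ is a flat connection form. We keep the part $|v|\le1/\eta$ and close off its two ends.

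At the end labeled $\pm$, define angles $\alpha,\varphi\in\RR/\ZZ$ by $\theta=\frac{4\pi}{3}\alpha+\tau_\pm\varphi$ and $x=a\varphi$. The $\alpha$-circle is $c$ and the $\varphi$-circle is $b^\pm$. Extend $k$ and $\vartheta$ in the form
\begin{align*}
k=dv^2+A(v)^2d\varphi^2,\qquad \vartheta=\tfrac{4\pi}{3}\,d\alpha+B(v)\,d\varphi,
\end{align*}
starting from $A=a$ and $B=\tau_\pm$, in three stages. In the first two, the transition is made with a fixed cutoff function stretched to length $T$.
\begin{enumerate}
\item Keep $A=a$, and let $B$ pass from $\tau_\pm$ to $0$.
\item Keep $B=0$, and let $\log A$ pass from $\log a$ to $\log R$.
\item Attach a disc with metric $R^2k_0$, and extend the bundle trivially with $\vartheta=\frac{4\pi}3d\alpha$. Here $k_0$ is a fixed metric which near the boundary is a cylinder of circumference $1$.
\end{enumerate}
The result is a circle bundle over a two-sphere $\Sigma$. In its total space, the two ends have been closed by solid tori with meridians $b^\pm$.

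Let $K$ be the Gauss curvature of $k$, and let $F=*\,d\vartheta$. In stage (1), $K=0$ and $|F|=|B'|/a$. In stage (2), $F=0$ and $K=-A''/A$. In stage (3), $F=0$ and $\nabla^iK=O(R^{-2-i})$. Choosing first $R$ and then $T$ large, we arrange that
\begin{align}\label{slow}
|\nabla^iK|+|\nabla^iF|\le\eta\qquad\text{for }0\le i\le1/\eta .
\end{align}

Let $P\to\Sigma$ be the associated bundle with fiber $D$, and put
\begin{align}
g_P=s^{-2}\bar g_P,\qquad \bar g_P=\frac{ds^2}{1-s^3}+(1-s^3)\,\vartheta^2+k .
\end{align}
Given $p\in\Sigma$, pull $P$ back by the exponential map at $p$, and trivialize it by radial parallel transport. By \eqref{slow},
\begin{align}\label{local}
\bar g_P=\bar g_S+O(\eta)
\end{align}
in any fixed $C^i$ norm on any fixed compact subset of $D\times\RR^2$. The two metrics agree on the fiber over $p$.

Over $|v|\le1/\eta$, the metric $g_P$ is a quotient of the soliton. In the original coordinates it is
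\begin{align}\label{f}
z^{-2}\big(f^{-1}dz^2+f\,d\xi_1^2+d\xi_2^2+du^2\big),\qquad f=1-z^3/\lambda^3 .
\end{align}
We replace the cusp $\overline C_\Lambda$ by $P\setminus\{r<1\}$. On $1\le r\le2$ we change $f$ to $1-\chi(r)z^3/\lambda^3$, where $\chi$ is a fixed cutoff equal to $0$ near $1$ and to $1$ near $2$.

Doing this at every cusp gives a compact manifold $\overline X$ with boundary $M(b)$, and a smoothly conformally compact metric $g$ on $X$. Each new piece is a disc bundle over $S^2$, with corners, and is attached along an interval times $\RR^2/\Lambda$. So $X$ is orientable if $W$ is, and van Kampen's theorem gives the fundamental group stated in Theorem \ref{fill}.

To extend $\rho$, fix a smooth nondecreasing function $\zeta$ with $\zeta(y)=y$ for $y\le\frac12$ and $\zeta(y)=1$ for $y\ge1$. On the new piece set
\begin{align}\label{rho}
\rho=z/\tilde r,\qquad \tilde r=\lambda\,\zeta(r/\lambda).
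\end{align}
This equals $z/r$ for $r\le\lambda/2$. It equals $s$ for $r\ge\lambda$, and we put $\rho=s$ over $\Sigma\setminus\{|v|\le1/\eta\}$ as well. Note that $s\le\rho\le2$.

\begin{lemma}\label{est}
Let $E=\Ric(g)+3g$. For small $\eta$ the following hold.
\begin{itemize}
\item[(a)] The functions $\rho$, $|d\log\rho|$ and $|\nabla^i\mathrm{Rm}|$, $0\le i\le4$, are uniformly bounded, and $-\frac32-C\eta\le\sec\le C\eta$.
\item[(b)] $|E|+|\nabla E|\le C\eta\rho^2$, and $E$ extends to a smooth tensor on $\overline X$.
\item[(c)] Uniformly as $\rho\to0$, we have $\sec=-1+O(\rho)$, $|d\log\rho|=1+O(\rho)$ and $\Delta\log\rho=-3+O(\rho)$.
\end{itemize}
\end{lemma}

\begin{proof}
Away from the new pieces, $g$ and $\rho$ are fixed and $g$ is hyperbolic, so all three statements hold there. On $1\le r\le2$, the metric differs from the hyperbolic one by $O(\lambda^{-3}z^3)$, together with all covariant derivatives. This gives (a) and the estimate in (b) on that region. On the rest of a new piece, (a) follows from \eqref{curv}, \eqref{local} and \eqref{rho}.

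To estimate $E$ for $g_P$, use the conformal change formula
\begin{align*}
\Ric(g_P)=\Ric(\bar g_P)+2s^{-1}\bar\nabla^2s+\big(s^{-1}\bar\Delta s-3s^{-2}|ds|^2_{\bar g_P}\big)\bar g_P .
\end{align*}
For $\bar g_P$, the map $P\to\Sigma$ is a Riemannian submersion with totally geodesic fibers. The vertical part of the bracket of two horizontal fields is a multiple of $\partial_\theta$, which annihilates $s$. Hence $\bar\nabla^2s$ is the Hessian of $s$ on the fiber, extended by zero, exactly as for $\bar g_S$. Since $g_S$ is Einstein, on the fiber over $p$ we have
\begin{align*}
E=\Ric(\bar g_P)-\Ric(\bar g_S).
\end{align*}
By O'Neill's formulas this is a linear expression in $K$, $F^2$ and $dF$, with fixed coefficients that are smooth on $D$. So $E$ and $\bar\nabla E$ are $O(\eta)$ with respect to $\bar g_P$. With respect to $g_P$ this gives $|E|+|\nabla E|\le C\eta s^2$. Finally, $\rho^2E$ is smooth on $\overline X$, and the estimate shows that it vanishes to second order on the boundary. This proves (b).

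For (c), the curvature estimate follows from \eqref{local} and \eqref{f} by conformal change, since $s\le\rho$. On a new piece, $|d\log z|^2=1+O(s^3)$ and $\Delta\log z=-3+O(s^3)$. The $i$th derivatives of $\log\tilde r$ in the variables $(z,u)$ are $O(\tilde r^{-i})$ for $i\ge1$. So $|d\log\tilde r|$ and $\Delta\log\tilde r$ are $O(z/\tilde r)=O(\rho)$, and (c) follows.
\end{proof}

\subsection{The linear estimate}\label{inverse}

The injectivity radius of $g$ is not bounded below uniformly, so we define norms on the tangent spaces. For a small fixed $r_0$, put
\begin{align*}
\|h\|_k=\sup_{p\in X}\ \rho(p)^{-\nu}\,\|\exp_p^*h\|_{C^{k,1/2}(B_{r_0})} .
\end{align*}
These are norms on $C^k_\nu$. By Lemma \ref{est}(a), the metrics $\exp_p^*g$ are uniformly controlled on $B_{r_0}$. The Schauder estimates therefore give
\begin{align}\label{schauder}
\|h\|_2\le C\big(\|Lh\|_0+\sup\rho^{-\nu}|h|\big).
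\end{align}

\begin{proposition}\label{inv}
For small $\eta$, the map $L:C^2_\nu\to C^0_\nu$ is an isomorphism, and $\|h\|_2\le C\|Lh\|_0$.
\end{proposition}

\begin{proof}
Since the index is zero, only the estimate needs proof.

We first treat the region near infinity. For $\beta\in\{\frac32,\frac74\}$ we have $\beta(3-\beta)\ge\frac{35}{16}$. On a hyperbolic manifold, $\langle\mathring Rh,h\rangle\le|h|^2$. By Lemma \ref{est}(c) and Kato's inequality, there is a uniform $\rho_0>0$ such that on $\{\rho<\rho_0\}$
\begin{align*}
\Delta\rho^\beta\le-\tfrac{34}{16}\rho^\beta,\qquad \Delta|h|\ge-\tfrac{33}{16}|h|-|Lh|,
\end{align*}
the latter wherever $h\ne0$.

Let $w=\rho^\nu+t\rho^{3/2}$ with $t>0$. For nonzero $h\in C^2_\nu$, the function $|h|/w$ tends to zero at infinity, so it attains a positive maximum $m$. If this happens at a point with $\rho<\rho_0$, then at that point
\begin{align*}
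0\ge\Delta(|h|-mw)\ge\tfrac1{16}mw-|Lh| .
\end{align*}
Letting $t\to0$ and using \eqref{schauder}, we obtain
\begin{align}\label{core}
\|h\|_2\le C\Big(\|Lh\|_0+\sup_{\rho\ge\rho_0}|h|\Big).
\end{align}

Suppose now that the estimate fails. Then there are $\eta_i\to0$, corresponding filling data and approximate solutions $(X_i,g_i)$, and tensors $h_i$ with $\|h_i\|_2=1$ and $\|Lh_i\|_0\to0$. By \eqref{core}, there are points $p_i$ with $\rho(p_i)\ge\rho_0$ at which $|h_i|$ is bounded below.

In each case below, we pull $g_i$ back to larger and larger compact subsets of a model space by local diffeomorphisms. The metrics converge smoothly, and lifts of the $p_i$ stay in a compact set. A subsequence of the $h_i$ then converges in $C^2_{\rm loc}$ to a nonzero solution of $Lh=0$. After passing to a subsequence, either Case 1 holds, or all $p_i$ lie in the piece replacing one fixed cusp and $r_i=r(p_i)\to\infty$. Here we set $r=\infty$ over $\Sigma\setminus\{|v|\le1/\eta_i\}$.

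\smallskip
\noindent\textit{Case 1: the $p_i$ stay in a compact subset of $W$.} The model is $W$, and $|h|\le C\rho^\nu$. This contradicts Proposition \ref{liouville}(a).

\smallskip
\noindent\textit{Case 2: $r_i\to\infty$ and $r_i/\lambda_i\to0$.} Unwrap the torus, translate $\xi$ so that it vanishes at $p_i$, and divide $(z,u,\xi)$ by $r_i$. By \eqref{f} and \eqref{rho}, the model is $\HH^4$ and $|h|\le C(z/r)^\nu$. The tensor $h_i$ is invariant under the lattice $\Lambda/r_i$. These lattices become dense, so $h$ is invariant under all translations of $\xi$. This contradicts Proposition \ref{liouville}(b).

\smallskip
\noindent\textit{Case 3: $r_i/\lambda_i$ has a finite positive limit.} Use the coordinates \eqref{rescale}, unwrap $x$, and translate it to vanish at $p_i$. The model is $S$, and $|h|\le C(s/\zeta(\hat r))^\nu$. This contradicts Proposition \ref{liouville}(c).

\smallskip
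\noindent\textit{Case 4: $r_i/\lambda_i\to\infty$.} Apply \eqref{local} at the image of $p_i$ in $\Sigma$. The model is $S$, and $|h|\le Cs^\nu$. This again contradicts Proposition \ref{liouville}(c).
\end{proof}

\subsection{Proof of Theorem \ref{fill}}\label{pffill}

We use the Bianchi gauge, as in \cite{Biq}. Let $\mathcal B_g(h)=-\operatorname{div}_gh+\frac12d\operatorname{tr}_gh$, and let $\delta^*$ be the symmetrized covariant derivative on $1$-forms. For $g'=g+h$, consider the equation
\begin{align}\label{gauge}
\Ric(g')+3g'+\delta^*_{g'}\mathcal B_g(h)=0 .
\end{align}
The left side equals $E+\frac12Lh+Q(h)$, where $Q$ vanishes to second order at $0$. By Lemma \ref{est}, $\|E\|_0\le C\eta$, and for small $h$ and $\tilde h$
\begin{align*}
\|Q(h)-Q(\tilde h)\|_0\le C\big(\|h\|_2+\|\tilde h\|_2\big)\|h-\tilde h\|_2 .
\end{align*}
By Proposition \ref{inv}, for small $\eta$ the map $h\mapsto-2L^{-1}(E+Q(h))$ is a contraction of a ball of radius $C\eta$ in $C^2_\nu$. Its fixed point solves \eqref{gauge} and is smooth by elliptic regularity. The curvature of $g'$ differs from that of $g$ by $O(\eta)$. So for small $\eta$, the metric $g'$ satisfies \eqref{sec} and $\Ric(g')\le-2g'$.

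Put $\omega=\mathcal B_g(h)$. Applying $\mathcal B_{g'}$ to \eqref{gauge} gives $\nabla^*\nabla\omega-\Ric(\omega)=0$ with respect to $g'$. Since $|\omega|\to0$ at infinity, the maximum principle gives $\omega=0$. Hence $\Ric(g')=-3g'$.

It remains to check boundary regularity and nondegeneracy. The tensor $E$ is smooth on $\overline X$, so it has weight $2$, which is not an indicial root. Inverting the indicial operator gives a smooth tensor $h_2$ on $\overline X$ with $Lh_2+2E\in C^0_3$. Since $Q(h)\in C^0_{2\nu}$, we get $L(h-h_2)\in C^0_{5/2}$. By Section \ref{lin}, $L$ is an isomorphism at both of the weights $\frac74$ and $\frac52$, so $h-h_2\in C^2_{5/2}$. Therefore $\rho^2g'$ is of class $C^{2,1/2}$ on $\overline X$, and $g'$ has the same smooth conformal infinity as $g$.

Finally, $L_{g'}-L_g:C^2_\nu\to C^0_\nu$ has norm $O(\eta)$. So $L_{g'}$ is injective on $C^2_\nu$, and $g'$ is nondegenerate by Section \ref{lin}. The theorem follows with $\ell=4\pi/(3\eta)$. \qed

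\section{Surgery constructions}

To apply Theorem \ref{fill}, we need one hyperbolic manifold $W$ together with filling data for which the $c_j$ become long while $M(b)$ stays fixed. We get this by splitting each surgery into two large twists that almost cancel.

\begin{proposition}\label{surgery}
Let $N_0$ be a closed connected three-manifold, and let $\pi:N\to N_0$ be a double cover, possibly trivial. Let $K_1\cup\dots\cup K_n$ be a link in $N$, and let $M$ be obtained by integral surgery on some of its components. Then there are an admissible manifold $W$ and a sequence of filling data with
\begin{align*}
M(b)\cong M,\qquad \min_j|c_j|\to\infty .
\end{align*}
The manifold $W$ is an open subset of the real line bundle associated with $\pi$. The quotient of $\pi_1(W)$ by the normal closure of the $\Lambda_j$ is the quotient of $\pi_1(N_0)$ by the normal closure of the loops $\pi(K_i)$.
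\end{proposition}

\begin{proof}
After a small isotopy, there are disjoint solid torus neighborhoods $U_i$ of the $K_i$ such that $\pi$ is injective on their union. If $K_i$ is surgered, write its surgery slope as $\mu+\kappa$, where $\mu$ is the meridian and $\kappa$ is a longitude. Let $K_i'\subset U_i$ be the parallel copy of $K_i$ determined by $\kappa$. We denote the corresponding meridian and longitude of $K_i'$ by the same letters. On the other components, choose any longitude $\kappa$.

By Section \ref{three}, there is a null-homotopic knot $J$ in the exterior of the $\pi(K_i)$ and $\pi(K_i')$ such that the complement $Y_0\subset N_0$ of all these knots is hyperbolic of finite volume. Being null-homotopic, $J$ has a solid torus neighborhood over which $\pi$ is trivial. Thus $Y=\pi^{-1}(Y_0)\to Y_0$ is trivial over every cusp. Let $W$ be given by \eqref{line}. Killing the meridians in $\pi_1(W)=\pi_1(Y_0)$ gives $\pi_1(N_0)$, and then killing the longitudes gives the group in the statement.

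Each cusp of $Y_0$ has two lifts to $Y$. Label by $+$ the lift around $K_i$ or $K_i'$, and label the two lifts for $J$ arbitrarily. For an integer $q$, take the filling data in Table \ref{slopes}.

\begin{table}[ht]
\caption{Filling data}\label{slopes}
\renewcommand\arraystretch{1.3}
\begin{tabular}{llll}
\hline
Knot & $c$ & $b^+$ & $b^-$\\ \hline\hline
surgered $K_i$ & $2\mu+(2q+1)\kappa$ & $\mu+(q+1)\kappa$ & $\mu+q\kappa$\\
$K_i'$ & $\mu-(q+1)\kappa$ & $\mu-q\kappa$ & $\mu-q\kappa$\\
other $K_i$, and $J$ & $q\mu+\kappa$ & $\mu$ & $\mu$\\ \hline
\end{tabular}
\end{table}

In each row, $\det(c,b^+)$ and $\det(c,b^-)$ have absolute value $1$. Since $W$ does not depend on $q$, all the lengths $|c|$ tend to infinity with $q$.

To identify $M(b)$, first make the fillings in the last row, which restore those knots and their translates. For a surgered component, the exterior of $K_i\cup K_i'$ in $U_i$ is the product of a pair of pants with the circle $\kappa$. Fill its two inner boundary tori along $\mu+q_1\kappa$ and $\mu+q_2\kappa$. Both slopes meet the circle fiber once, so the result is a circle bundle over a disc. It is therefore a solid torus, and its meridian is $\mu+(q_1+q_2)\kappa$.

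In $U_i$ we have $q_1+q_2=1$, which is the required surgery. In the translate of $U_i$ by the deck transformation we have $q_1+q_2=0$, which is the trivial surgery. Hence $M(b)\cong M$ for every $q$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{pfmain}

First let $M$ be connected. If $M$ is orientable, put $N=S^1\times S^2$. Otherwise, let $N$ be the quotient of $S^1\times S^2$ by the product of the two antipodal maps, which is the nonorientable $S^2$-bundle over $S^1$. In both cases the antipodal map of $S^2$ acts freely on $N$, with quotient $N_0\cong S^1\times\RP^2$.

By Section \ref{three}, $M$ is obtained by integral surgery on a link in $N$. Add to this link one unsurgered component that generates $\pi_1(N)=\ZZ$. Proposition \ref{surgery} and Theorem \ref{fill} give a nondegenerate Poincar\'e--Einstein manifold $X$ with boundary $M$ which satisfies \eqref{sec}, and
\begin{align*}
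\pi_1(X)=\pi_1(N_0)/\pi_1(N)=\ZZ/2\ZZ .
\end{align*}
If $M$ is orientable, the deck transformation reverses the orientation of $N$. Then $W$ is orientable, and so is $X$.

Now let $M$ have components $M_1,\dots,M_d$, and let $W_i$ be the admissible manifold just used for $M_i$. Let $W'$ be given by Proposition \ref{surgery} for the trivial double cover of $S^3$ and one unsurgered knot. Its boundary has two components, each of which is filled to $S^3$.

Using Klein combination, form the chain
\begin{align*}
W=W_1\,\natural\,W'\,\natural\,W_2\,\natural\cdots\natural\,W'\,\natural\,W_d,
\end{align*}
where each copy of $W'$ is joined to its two neighbors at different boundary components. Then $W$ is admissible, and it is orientable if $M$ is. The sums are made away from the cusps. With the filling data of the summands, the $i$th component of $M(b)$ is therefore the connected sum of $M_i$ with copies of $S^3$. So $M(b)\cong M$, and Theorem \ref{fill} applies for large $q$. \qed

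\subsection{Proof of Theorem \ref{worm}}\label{pfworm}

For (a), take $N_0=S^3$ and the trivial double cover, oriented as the boundary of $S^3\times[-1,1]$. Place an integral surgery presentation of $M_1$ in one sheet and one of $M_2$ in the other. Proposition \ref{surgery} and Theorem \ref{fill} give a Poincar\'e--Einstein manifold with boundary $M_1\sqcup M_2$. Its fundamental group is a quotient of $\pi_1(S^3)$, so it is trivial.

For (b), choose a presentation with $d$ generators and $n$ relators. Let $N_0$ be the connected sum of $d$ copies of $S^1\times S^2$, again with the trivial double cover. In one sheet, choose a link whose $n$ components represent the relators, and perform no surgery. The same two results give an orientable nondegenerate Poincar\'e--Einstein manifold with the given fundamental group. \qed

\end{document}
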